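\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Explicit Balanced-Chain Systems of Polynomial Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study set systems that contain, for every balanced $\pm1$ coloring of $n$
elements, a maximal chain whose color sums stay between $-1$ and $1$. These
systems govern the power of the rank method against multilinear branching
programs, and the smallest known explicit ones had size $n^{O(\log n)}$.
They can be viewed as search schemes for signed errors. We give a deterministic
construction of polynomial size, and derive a full-rank polynomial computed by
a uniform multilinear branching program of polynomial size.
\end{abstract}

\section{Introduction}

Lower bounds for multilinear computation are a long-standing theme of algebraic
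complexity. The standard tool is the \emph{min-partition rank} method of
Raz~\cite{Raz}. A multilinear polynomial is \emph{full-rank} if its coefficient
matrix is nonsingular for every split of the variables into two equal halves.
Such a polynomial needs multilinear formulas of size $n^{\Omega(\log n)}$, yet
explicit ones have multilinear circuits of polynomial size~\cite{Raz,RY}.

Algebraic branching programs lie between these two models and are less well
understood. For them, the method has given only nearly quadratic lower
bounds~\cite{AKV}. In the other direction, Dvir et al.~\cite{DMPY} built a small
explicit program that has full rank for a special family of splits, but not
necessarily for all splits.

Fabris, Limaye, Srinivasan and Yehudayoff~\cite{FLSY} turned the question into
a combinatorial one. A family of subsets of $[n]=\{1,\ldots,n\}$, with $n$
even, is a \emph{balanced-chain system} if for every $f\colon[n]\to\{-1,1\}$
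with sum zero, it contains sets
$\emptyset=C_0\subset C_1\subset\cdots\subset C_n=[n]$ such that
$|f(C_t)|\le1$ for all $t$. Here $f(C)=\sum_{x\in C}f(x)$. A small system
yields a small program for a full-rank polynomial, and a small program yields
a small system with logarithmic imbalance.

Recursive halving gives an \emph{explicit} system of size $n^{O(\log n)}$, and
$\Omega(n^2)$ sets are necessary. Fabris et al.\ proved that systems of size
$n^{O(\log n/\log\log n)}$ exist. Kush~\cite{Kush} announced that systems of
polynomial size exist. (We could not confirm Lemma~4.1 of that preprint, which
seems to treat an already inspected element as fresh, and we do not use it.)
Both arguments handle a random coloring and then take a union of randomly
permuted copies. Neither gives a deterministic construction, and to our
knowledge the explicit bound has remained $n^{O(\log n)}$.

A related covering problem arises in approximate string matching. Extending
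the bidirectional search of Lam et al.~\cite{Lam}, Kucherov, Salikhov and
Tsur~\cite{KST} introduced \emph{search schemes}. A pattern is cut into parts,
and a few orders of the parts are prepared, each growing at two ends. For every
distribution of errors, one of the orders keeps the accumulated number of
errors within prescribed bounds. A balanced-chain system can be viewed as an
analogue of such a scheme for signed errors.

In this paper, we construct a balanced-chain system of size $n^{O(1)}$ in
deterministic polynomial time. Each set has a name of $O(\log n)$ bits, from
which membership is decided in polylogarithmic time. We first restate the
problem in terms of search schemes (Section~\ref{sec:schemes}). In
Section~\ref{sec:analysis} we show that a sufficiently regular hierarchy of
parts can be ordered with bounded sums, and that pseudorandom shuffles produce
such a hierarchy. We then prove that the shuffles needed for any one set have a
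total description of $O(\log n)$ bits (Section~\ref{sec:descriptions}).
Finally, Section~\ref{sec:abp} gives the application to branching programs.

\section{Signed search schemes}\label{sec:schemes}

Think of $f$ as a distribution of positive and negative errors. A maximal chain
is an order of processing the elements, and it \emph{covers} $f$ if the
accumulated error stays in $[-1,1]$. For example, the coloring ${+}{+}{-}{-}$
is not covered by the order $1234$. It is covered by the bidirectional order
$2314$, whose accumulated errors are $1,0,1,0$. A balanced-chain system is thus
a search scheme with constant bounds. Its cost is the number of distinct
processed sets, so it may contain exponentially many orders. Bidirectional
orders alone do not suffice, since chains of intervals have imbalance
$n^{\Omega(1)}$ on most colorings~\cite{FLSY}. We therefore work with a
hierarchy of parts.

The definitions are as follows. Logarithms are binary, and
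$\ell=\lceil\log n\rceil$. Add dummy elements with $f=0$, so that the ground
set becomes $U=\{0,1\}^\ell$. A \emph{labeling} is a bijection
$\lambda\colon U\to\{0,1\}^\ell$. A binary string $v$ of length $d\le\ell$ is a
\emph{node} of \emph{depth} $d$. Under a given labeling, we identify $v$ with
the set of elements whose labels begin with $v$, and write $|v|=2^{\ell-d}$ for
the size of this set. A prefix of negative length is empty, and a prefix of
length above $\ell$ is the whole label.

A \emph{decision tree} is a nonempty prefix-closed set $S$ of nodes in which
every inner node has both children, and some leaves are marked. Under a
labeling, it \emph{represents} the union of its marked leaves. It is
\emph{$\omega$-narrow} if it has at most $\omega$ nodes of each depth. For
constant $\omega$, such a tree is encoded by $O(\ell)$ bits.

Let $D$ be a set of depths containing $0$ and $\ell$. A \emph{window} of $D$ is
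a pair $(a,b)$ of consecutive members of $D$. It has length $b-a$ and occupies
the bit positions $a+1,\ldots,b$. The \emph{energy} of a node $V$ of depth $a$
is $e(V)=\sum_u f(u)^2$, summed over the descendants $u$ of $V$ of depth $b$.

The construction has two ingredients.

\paragraph{Two frontiers.}
Given an order of the parts, we order their subparts by advancing two
frontiers, one over the nonnegative subparts and one over the negative ones.
This is the classical greedy rearrangement of a series. If all parts behave
like random sets, the frontiers remain close, and every processed set has a
narrow decision tree.

\paragraph{Shared seeds.}
To make all parts behave in this way, we shuffle the labels in $O(\log\ell)$
passes with shorter and shorter windows. Gradual reductions of this kind are
familiar in derandomization~\cite{CRSW,GKM}, where they cost extra
$\log\log n$ factors in the seed length. Here too, a fresh seed for each window
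would cost $\Theta(\ell\log\ell)$ bits. We instead let many windows share a
list of seeds, each taking the first seed that works for it. A single pass may
still be expensive for some sets, but for no set are many passes expensive.

\section{Analysis of hierarchies}\label{sec:analysis}

Fix a balanced coloring $f$. In this section we find a labeling and an order
that are suited to $f$. Their descriptions are treated in
Section~\ref{sec:descriptions}.

\subsection{Ordering a regular hierarchy}

For an integer $\Lambda$, call a labeling \emph{$\Lambda$-regular} if there is
a set of depths $D\ni0,\ell$ such that
\begin{itemize}
\item every window $(a,b)$ of $D$ has $2^{b-a}\le\Lambda$;
\item every node $u$ with depth in $D$ has $|f(u)|\le\Lambda\sqrt{|u|}$;
\item every node $V$ with depth in $D\setminus\{\ell\}$ has $e(V)\ge|V|/4$.
\end{itemize}

\begin{lemma}\label{lem:order}
For every $\Lambda$ there is an $\omega$ with the following property. If a
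labeling is $\Lambda$-regular, then $U$ can be ordered so that every prefix $C$
of the order has $|f(C)|\le1$ and is represented by an $\omega$-narrow tree.
\end{lemma}

\begin{proof}
Let $D=\{d_0<\cdots<d_J\}$. Call the nodes of depth $d_j$ the \emph{parts of
level $j$}, and let $L_j$ be their size. We define an order $O_j$ of these
parts, starting with the root alone.

Given $O_j=(u_1,\ldots,u_N)$, list the subparts of $u_1$, then those of $u_2$,
and so on. Separate this list into the subparts with $f\ge0$ and those with
$f<0$. Form $O_{j+1}$ by taking the next nonnegative subpart when the current
sum is at most $0$, and the next negative subpart otherwise. Once a list is
exhausted, append the other, which moves the sum monotonically to $f(U)=0$.
The absolute value of a prefix sum never exceeds the largest $|f(u)|$ on the
level. In particular, it is at most $1$ for $O_J$.

We first show that the two frontiers stay close. Let $Y$ be a prefix of
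$O_{j+1}$. For each of the two lists, take the index $t$ of the part $u_t$
containing its first unused subpart, or $N+1$ if the list is exhausted. Let
$\alpha(Y)\le\beta(Y)$ be these two indices. Parts with $t<\alpha(Y)$ lie in
$Y$, and parts with $t>\beta(Y)$ are disjoint from $Y$. From the parts strictly
in between, $Y$ contains exactly the subparts of one sign.

Both $f(Y)$ and $f(u_1\cup\cdots\cup u_{\alpha(Y)-1})$ are at most
$\Lambda\sqrt{L_j}$ in absolute value. Each of $u_{\alpha(Y)}$ and
$u_{\beta(Y)}$ contributes at most $\Lambda^2\sqrt{L_j}$ to $|f(Y)|$. So, over
the parts in between, the subparts of one sign have total absolute value at
most $(2\Lambda^2+2\Lambda)\sqrt{L_j}$. The total for the other sign differs
from this by a difference of two prefix sums of $O_j$, hence by at most
$2\Lambda\sqrt{L_j}$. On the other hand, the subparts of each $u_t$ have total
absolute value at least $\sqrt{e(u_t)}\ge\sqrt{L_j}/2$. Therefore
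\[
\beta(Y)-\alpha(Y)+1\le h:=8\Lambda^2+12\Lambda+2 .
\]

Now let $C$ be a prefix of $O_J$. We claim that every $O_j$ has prefixes
$Y\subseteq C\subseteq Y'$ that differ in at most $4h$ parts. This is trivial
for $j=J$. Suppose that $Y,Y'$ are such prefixes of $O_{j+1}$. The parts of
level $j$ before index $\alpha(Y)$ lie in $C$, and those after $\beta(Y')$ are
disjoint from $C$. Of the remaining indices, at most $2h$ belong to
$[\alpha(Y),\beta(Y)]\cup[\alpha(Y'),\beta(Y')]$. Any other one gives a part
contained in $Y'\setminus Y$. Such a part has at least two subparts, so there
are at most $2h$ of them. The claim follows.

Thus $C$ splits at most $4h$ parts of each level, and at most $4h\Lambda$ nodes
of each depth. The root, the split nodes and their children form a decision
tree for $C$, and we can take $\omega=8h\Lambda$.
\end{proof}

\subsection{Shuffling a window}

We use three published results.
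\begin{itemize}
\item[(A)] For all $r,k,\varepsilon$, there is a family of permutations of
$\{0,1\}^r$, indexed by seeds of $O(kr+\log(1/\varepsilon))$ bits, such that the
images of any $k$ distinct points under a random member are $\varepsilon$-close,
in statistical distance, to their images under a uniform permutation. A member
is evaluated in time polynomial in $r$, $k$ and $\log(1/\varepsilon)$
\cite{KNR}.
\item[(B)] Let $Y$ be the sum of $m$ values drawn without replacement from a
population of variance at most $1$, all of whose values are within $B$ of the
mean. Then $\Pr[|Y-\E Y|\ge t]\le2\exp(-t^2/(2m+2Bt/3))$. This is Bernstein's
inequality, valid without replacement by \cite[Theorem~4]{Hoeffding}.
\item[(C)] Let $\varphi$ be convex and $L$-Lipschitz on $[0,1]^M$ in the
Euclidean norm. Let $Z$ be its value on a fixed vector whose coordinates are
uniformly permuted. Then $\Pr[|Z-\E Z|\ge t]\le2\exp(-ct^2/L^2)$ for an
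absolute constant $c>0$ \cite{ACW}.
\end{itemize}

Let $s$ be a multiple of $4$, let $s/2\le r\le3s/2$, and put $M=2^r$,
$Q=2^{s/32}$ and $G=2^{s/4}=Q^8$. Call $w\colon\{0,1\}^r\to\mathbb R$
\emph{flat} if
\[
\sum_z w(z)^2=M,\qquad \max_z w(z)^2\le4Q,\qquad \Big(\sum_z w(z)\Big)^2\le4QM .
\]
For a permutation $\pi$ and a string $p$ of length $j$, let $W(p)$ be the sum
of $w(z)$ over the $m=2^{r-j}$ strings $z$ such that $\pi(z)$ begins with $p$.
We say that $\pi$ is \emph{good} for $w$ if
\begin{itemize}
\item[(G1)] $W(p)^2\le m\sqrt Q/2$ for every $p$ with $s/4\le j\le r-s/4$;
\item[(G2)] for every string $q$ of length at most $r-s/4$, the $G$ strings $p$
that extend $q$ by $s/4$ bits satisfy $|\sum_pW(p)^2-Gm|\le Gm/Q$.
\end{itemize}

\begin{lemma}\label{lem:shuffle}
For all sufficiently large $s$ and all $r$ as above, there is a family of
permutations with seeds of $O(s)$ bits, evaluable in time $s^{O(1)}$, such that
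for every flat $w$ a random member is good with probability at least
$1-2^{-10s}$.
\end{lemma}

\begin{proof}
There are at most $4M$ conditions. Write each as $|X|\le1$, where
\[
X=\sqrt2\,Q^{-1/4}\,\frac{W(p)}{\sqrt m}
\qquad\text{or}\qquad
X=Q(Z^2-1),\quad Z=\Big(\frac1{Gm}\sum_pW(p)^2\Big)^{1/2}.
\]
Suppose first that $\pi$ is uniform. We show that $|X|\le Q^{-1/10}$, except
with probability $\exp(-Q^{\Omega(1)})$. Let $\bar w$ be the mean of $w$. In
both conditions $m/M\le1/G$, so
\[
\bar w^2\le\frac{4Q}{M}\le4Q^{-7},\qquad
(\E W(p))^2=m^2\bar w^2\le4mQ^{-7}.
\]

In (G1) we have $m\ge Q^8$. Apply (B) with $B=4\sqrt Q$ and $t=Q^{1/8}\sqrt m$.
It gives $|W(p)|\le2Q^{1/8}\sqrt m$, except with probability
$2\exp(-Q^{1/4}/3)$, as required.

In (G2), the variance of $W(p)$ is $m(1-\bar w^2)(M-m)/(M-1)$, so
$\E Z^2=1\pm O(Q^{-7})$. As a function of the permuted weights, $Z$ is convex
and $G^{-1/2}$-Lipschitz. The weights lie in an interval of length $4\sqrt Q$,
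so (C) gives
\[
\Pr[|Z-\E Z|\ge t]\le2\exp(-ct^2Q^7/16).
\]
Hence $Z$ has variance $O(Q^{-7})$, and $\E Z=1\pm O(Q^{-7})$. Taking
$t=Q^{-3}$, we get $|X|\le3Q^{-2}$, except with probability $2\exp(-cQ/16)$.

Each $X$ is a polynomial of degree at most $2$ in the indicators of the events
$\pi(z)=z'$, and the absolute values of its coefficients sum to at most $M^5$.
In particular $|X|\le M^5$. For $k=4000$ and large $s$, it follows that
$\E X^k\le2Q^{-k/10}$.

Now draw $\pi$ from the family of (A) for $2k$ points and error $M^{-6k}$. The
expectation of each monomial of $X^k$ changes by at most $M^{-6k}$, so $\E X^k$
changes by at most $M^{-k}\le Q^{-k/10}$. By Markov's inequality, some
condition fails with probability at most
$4M\cdot3Q^{-k/10}\le12\cdot2^{-11s}\le2^{-10s}$.
\end{proof}

For a given $s$, we pad the seeds so that they have the same length for all $r$.

\subsection{Computing a regular hierarchy}\label{sec:passes}

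Fix a constant power of two $s^*$ such that Lemma~\ref{lem:shuffle} holds for
$s\ge s^*$, and the sum of $2^{-s/32}$ over all powers of two $s\ge s^*$ is at
most $1/2$. Assume $\ell\ge s^*$. Let $s_1$ be the power of two with
$\ell<s_1\le2\ell$, let $s_{i+1}=s_i/2$, and define $I$ by $s_I=s^*$. For
$1\le i\le I+1$, put $Q_i=2^{s_i/32}$, $H_i=3s_i$, and
\[
D_i=\{0,\ell\}\cup\{\text{positive odd multiples of $s_i/2$ that are at most
$\ell-s_i/2$}\}.
\]
Then $D_1=\{0,\ell\}$, and the windows of $D_i$ have lengths in
$[s_i/2,3s_i/2]$. Every member of $D_{i+1}$ other than $0$ and $\ell$ is at
distance at least $s_i/4$ from $D_i$. As in Chaikin's corner
cutting~\cite{Chaikin}, the old boundaries are discarded. This matters because
a pass cannot change the sums of the nodes on its own boundaries.

Let $\lambda_1$ be the identity. Pass $i$, for $1\le i\le I$, turns $\lambda_i$
into $\lambda_{i+1}$. We maintain the following invariant for $\lambda_i$ and
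$D_i$.
\begin{itemize}
\item[(I1)] Every node $u$ with depth in $D_i$ has $f(u)^2\le Q_i|u|$.
\item[(I2)] Every node $V$ with depth in $D_i\setminus\{\ell\}$ has
\[
\tfrac12\prod_{j<i}(1-1/Q_j)\le e(V)/|V|\le\prod_{j<i}(1+1/Q_j).
\]
\end{itemize}
By the choice of $s^*$, (I2) implies $1/4\le e(V)/|V|\le2$. Consider a window
$(a,b)$ of $D_i$ and a node $V$ of depth $a$. Under the invariant, the function
\[
w_V(z)=f(Vz)\sqrt{2^{b-a}/e(V)},\qquad z\in\{0,1\}^{b-a},
\]
is flat for $s=s_i$. Here $Vz$ is the concatenation of $V$ and $z$.

A \emph{site} of pass $i$ consists of a window $(a,b)$ of $D_i$ and a string
$y$ of length $\max(0,a-3H_i)$. It \emph{governs} the nodes of depth $a$ that
begin with $y$, of which there are at most $2^{9s_i}$. A seed is \emph{good}
for the site if it is good for $w_V$ for every governed node $V$.

Divide the windows of $D_i$ into \emph{batches} of $s_i$ consecutive windows,
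the last batch possibly being smaller. Give every batch its own infinite list
of independent random seeds. Each site takes the first seed in the list of its
batch that is good for it. The position of this seed is the \emph{rank} of the
site. By Lemma~\ref{lem:shuffle}, conditioned on all earlier passes,
\begin{equation}\label{eq:rank}
\Pr[\text{the rank of a given site exceeds }t]\le2^{-s_it}.
\end{equation}
In particular, all ranks are finite with probability $1$.

To obtain $\lambda_{i+1}(x)$ from $\lambda_i(x)$, permute the contents of every
window, using the seed of the site whose string $y$ is a prefix of
$\lambda_i(x)$. The seed of a window depends only on earlier bits, so the pass
can be undone from left to right. For $d\in D_i$, the prefixes of length $d$
before and after the pass thus determine each other. This has two consequences.
\begin{itemize}
\item[(P1)] Given pass $i$, the first $d$ bits of either of $\lambda_i(x)$ and
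$\lambda_{i+1}(x)$ determine the first $d-3s_i/2$ bits of the other.
\item[(P2)] The elements of a node of depth $d$ under $\lambda_{I+1}$ share the
first $d-H_i$ bits of their $\lambda_i$-labels, since
$\sum_{j\ge i}3s_j/2\le H_i$.
\end{itemize}

\begin{lemma}\label{lem:regular}
The invariant holds for all $i\le I+1$. Consequently, $\lambda_{I+1}$ is
$2^{s^*}$-regular.
\end{lemma}

\begin{proof}
Condition (I1) always holds at depths $0$ and $\ell$. For $i=1$, the root has
energy $n\in(2^{\ell-1},2^\ell]$, which gives (I2). Assume the invariant for
$i$, and write $s=s_i$.

Let $u$ be a node under $\lambda_{i+1}$ of depth
$d\in D_{i+1}\setminus\{0,\ell\}$. Then $a+s/4\le d\le b-s/4$ for a window
$(a,b)$ of $D_i$, and $u$ lies in an old node $V$ of depth $a$. Undoing the
normalization in (G1), we get
\[
f(u)^2\le\frac{\sqrt{Q_i}}2\cdot\frac{e(V)}{|V|}\,|u|\le Q_{i+1}|u|.
\]

Now let $(a',b')$ be a window of $D_{i+1}$. There is a window $(a,b)$ of $D_i$
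with $a+s/4\le b'\le b$. Every node $v$ of depth $b'-s/4$ lies in an old node
$V$ of depth $a$. By (G2), the sum of $f(u)^2$ over the descendants of $v$ of
depth $b'$ is within a factor $1\pm1/Q_i$ of $|v|\,e(V)/|V|$. Since
$b'-a'\ge s/4$, each node of depth $a'$ is a disjoint union of such nodes $v$.
Summing over them gives (I2).

The last assertion follows by taking $D=D_{I+1}$.
\end{proof}

\section{Properties of descriptions}\label{sec:descriptions}

Let $\omega$ be the constant of Lemma~\ref{lem:order} for $\Lambda=2^{s^*}$.
From now on, trees are $\omega$-narrow, and their nodes refer to
$\lambda_{I+1}$. This labeling depends on $f$ and is too long to write down.
However, a single tree involves only a few of its seeds.

A \emph{key} of a tree $S$ in pass $i$ consists of a window $(a,b)$ of $D_i$
and a node $v\in S$ of depth $\max(0,a-2H_i)$. We require that $v$ be the root,
or have a descendant in $S$ at least $H_i$ levels below it. By (P2), all
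elements of $v$ use the same site for this window, which we call the site of
the key. The keys depend only on $S$, and there are at most $\omega$ per
window.

For a batch $B$, let $s_B$ be the value $s_i$ of its pass, and let $m_B$ be the
number of keys in its windows. Let $R_B$ be the largest rank of their sites, or
$1$ if $m_B=0$. The \emph{description} of $S$ consists of
\begin{enumerate}
\item the tree $S$ with its marks;
\item for every batch $B$, the number $R_B$ in unary and the first $R_B$ seeds
of its list;
\item for every key, the rank of its site.
\end{enumerate}
The \emph{excess} of $S$ is $\Xi(S)=\sum_Bs_B(R_B-1)$, summed over the batches
of all passes.

\begin{lemma}\label{lem:decode}
The description of $S$ has $O(\ell+\Xi(S))$ bits. Given only $n$, the
description and an element $x$, one can decide whether $x$ belongs to the set
represented by $S$, in time polynomial in $\ell$ and the length of the
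description.
\end{lemma}

\begin{proof}
A batch contributes $O(s_BR_B+m_B\log(2R_B))$ bits. Since $m_B\le\omega s_B$
and $\log(2R_B)\le\log(2s_B)+R_B/s_B$, this is $O(s_BR_B+m_B\log(2s_B))$.
Pass $i$ has at most $2\ell/s_i$ windows and at most $2\ell/s_i^2+1$ batches.
The $s_i$ are distinct powers of two, none above $2\ell$, so
\begin{equation}\label{eq:sums}
\sum_Bm_B\log(2s_B)\le\sum_i\frac{2\omega\ell}{s_i}\log(2s_i)=O(\ell),
\qquad
\sum_Bs_B\le\sum_i\Big(\frac{2\ell}{s_i}+s_i\Big)=O(\ell).
\end{equation}
This proves the bound on the length.

Let $u$ be a leaf of $S$, of depth $d$. In pass $i$, a window $(a,b)$ with
$a\le d+H_i$ forms a key with an ancestor of $u$, because $a-2H_i\le d-H_i$.
Define a bijection $\Psi_u$ of $\{0,1\}^\ell$ by simulating the passes as
follows. In each such window use the seed of that key, and leave all other
windows unchanged. The description suffices to evaluate $\Psi_u$.

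Let $x\in u$. We claim that before pass $i$, the simulated label of $x$ agrees
with $\lambda_i(x)$ on the first $d+H_i$ bits. This is clear for $i=1$. A
window of pass $i$ that meets the first $d+H_{i+1}$ positions lies within the
first $d+H_{i+1}+3s_i/2=d+H_i$ positions. It therefore has the correct
contents, and it is permuted with the seed that $x$ really uses. This proves
the claim for $i+1$.

Hence $\Psi_u(x)$ begins with $u$ for every $x\in u$. Since $\Psi_u$ is a
bijection, no other element has this property. It remains to test $x$ against
each marked leaf.
\end{proof}

The next lemma bounds the excess of all trees simultaneously. A direct union
bound is not available, because a tree is given in the final labels. The sites
that it uses in pass $i$ therefore depend on the seeds of pass $i$ and of later
passes. We remove this dependence by guessing $O(\ell)$ additional bits in
total.

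\begin{lemma}\label{lem:excess}
There is a constant $c_1$ such that, for every $f$, the lists can be chosen so
that all ranks are finite and $\Xi(S)\le c_1\ell$ for every tree $S$.
\end{lemma}

\begin{proof}
Fix $S$, and take its long-path decomposition~\cite{BF}. That is, every inner
node is joined to a child of maximum height, with ties broken in a fixed way.
This partitions $S$ into vertical paths, each ending in a leaf. A path that
does not contain the root hangs from a node of a longer path. Let $n_P$ be the
number of nodes of a path $P$, and $d_P$ the depth of its leaf.

Call $P$ \emph{$i$-active} if $n_P>H_i$. No path is $1$-active. For an
$i$-active path, let $y_{P,i}$ be the common prefix of length $d_P-H_i$ of the
$\lambda_i$-labels in its leaf, which exists by (P2). The node of a key in pass
$i$ is the root or lies on an $i$-active path $P$. In the first case the string
of its site is empty, and in the second it is a prefix of $y_{P,i}$. Thus the
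strings $y_{P,i}$ determine the sites of all keys in pass $i$.

Let $c_{P,i}$ consist of the last $2H_i$ bits of $y_{P,i}$, or of the whole
string if it is shorter. If $d_P>3H_i$, the first $d_P-3H_i$ bits are recovered
by one of two rules.
\begin{enumerate}
\item If $P$ is $(i-1)$-active, they are determined by $y_{P,i-1}$ and pass
$i-1$. This follows from (P1), since $d_P-H_{i-1}-3s_{i-1}/2=d_P-3H_i$.
\item Otherwise $n_P\le H_{i-1}=2H_i$. Then $P$ does not contain the root, and
it hangs from a node of depth $d_P-n_P$ on a longer, hence $i$-active, path
$P'$. By (P2), the strings $y_{P,i}$ and $y_{P',i}$ agree on the first
$d_P-n_P-H_i\ge d_P-3H_i$ bits, so we copy these bits from $y_{P',i}$.
\end{enumerate}
The rules are applied in order of increasing $i$, and for each $i$ in order of
decreasing $n_P$. The lengths of the strings $c_{P,i}$ depend only on $S$, and
their sum is at most
\[
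\sum_P\ \sum_{i:\,H_i<n_P}2H_i\le4\sum_Pn_P=4|S|=O(\ell).
\]

Now fix an \emph{arbitrary} assignment $c$ of bits to these strings. The two
rules still define strings $y_{P,i}$, and hence a site for every key. Define
the numbers $R_B$ and the excess $\Xi(S,c)$ from these sites. For every outcome
of the lists, $\Xi(S)=\Xi(S,c)$ for some $c$. For fixed $c$, the sites used in
pass $i$ depend only on the lists of earlier passes.

Condition on those earlier lists. By \eqref{eq:rank}, the rank $R$ of each of
these sites satisfies
\[
\E\,2^{s_i(R-1)/2}\le\sum_{t\ge0}2^{s_it/2}\,2^{-s_it}\le2 .
\]
Bounding a maximum by a sum, we obtain
$\E\,2^{s_B(R_B-1)/2}\le\max(1,2m_B)\le2^{m_B}$ for each batch $B$ of pass $i$.
These batches have independent lists. Taking conditional expectations from the
last pass to the first, and using \eqref{eq:sums}, we get
\[
\E\,2^{\Xi(S,c)/2}\le2^{\sum_Bm_B}=2^{O(\ell)} .
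\]
There are $2^{O(\ell)}$ pairs $(S,c)$. For a large enough constant $c_1$,
Markov's inequality and a union bound show that, with probability at least
$1/2$, none of them has $\Xi(S,c)>c_1\ell$.
\end{proof}

\begin{theorem}\label{thm:main}
For every even $n$, a balanced-chain system over $[n]$ of size $n^{O(1)}$ can
be constructed deterministically in time $n^{O(1)}$. Its sets are indexed by
strings of $O(\log n)$ bits, and membership in a set is decided from $n$ and
its index in time $(\log n)^{O(1)}$.
\end{theorem}

\begin{proof}
If $\ell<s^*$, take all subsets. Otherwise, let $c_2$ be a constant such that
every description of excess at most $c_1\ell$ has at most $c_2\ell$ bits. For
every string of at most $c_2\ell$ bits that has the format of a description,
take the set of elements of $[n]$ accepted by the algorithm of
Lemma~\ref{lem:decode}. Other strings index the empty set. This family is
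defined without reference to a coloring, and it meets the stated size and time
bounds.

Let $f$ be balanced, and choose the lists by Lemma~\ref{lem:excess}. The
labeling $\lambda_{I+1}$ is $2^{s^*}$-regular by Lemma~\ref{lem:regular}. By
Lemma~\ref{lem:order}, there is an order of $U$ in which every prefix $C$ has
$|f(C)|\le1$ and is represented by an $\omega$-narrow tree. This tree has a
description of at most $c_2\ell$ bits, so $C\cap[n]$ belongs to the family.
Deleting the dummy elements changes no sums and leaves a maximal chain in
$[n]$.
\end{proof}

Note that randomness serves only to prove that a short description exists. The
construction itself lists all short descriptions.

\section{Application to branching programs}\label{sec:abp}

A \emph{multilinear branching program} is an acyclic graph with a source and a
sink, whose edges are labeled by affine forms, such that no variable occurs in
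two labels on the same path. It computes the sum, over all source-to-sink
paths, of the product of the labels. Given a split of $x_1,\ldots,x_n$ into two
halves, the \emph{coefficient matrix} of a multilinear polynomial has rows and
columns indexed by the multilinear monomials in the two halves. Each entry is
the coefficient of the corresponding product.

As in the explicit constructions for circuits~\cite{RY,Volk}, we allow
auxiliary variables $y$ and compute ranks over $\mathbb F(y)$. The passage from
chains to programs is due to Fabris et al.~\cite{FLSY}. We include a version
that needs few auxiliary variables.

\begin{theorem}\label{thm:abp}
Given an even $n$, one can construct in deterministic polynomial time a
multilinear branching program with coefficients in $\{-1,0,1\}$, in the
variables $x_1,\ldots,x_n$ and $O(n\log n)$ variables $y$, with the following
property. For every field $\mathbb F$ and every split of the $x$-variables into
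equal halves, the coefficient matrix of its polynomial has rank $2^{n/2}$ over
$\mathbb F(y)$.
\end{theorem}

\begin{proof}
Take as vertices the sets of even size in the system of
Theorem~\ref{thm:main}, with source $\emptyset$ and sink $[n]$. A \emph{step}
of layer $t$ is a pair of vertices $A\subset A\cup\{u,v\}$ of sizes $2t-2$ and
$2t$. Number the steps of each layer by distinct strings of $g=O(\log n)$ bits.
Realize the step with number $z$ by a path of $g+1$ edges. The first edge has
label $x_u+x_v$. For $1\le j\le g$, the next edge has label $y_{t,j}$ if
$z_j=1$, and $1-y_{t,j}$ if $z_j=0$. This program is multilinear and has
polynomial size.

A split defines a balanced coloring $f$. Take a chain that covers $f$. Its sets
of even size have sum zero, so each step between them adds one variable from
each half. In every layer, set the $y$-variables to the number of the step used
by this chain. All other steps vanish, and the polynomial becomes
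$\prod(x_u+x_v)$ over a perfect matching between the halves. The coefficient
matrix of this product is a permutation matrix. Hence the determinant of the
original matrix is a nonzero polynomial in $y$.
\end{proof}

An important feature of Theorem~\ref{thm:abp} is its uniformity. Full rank
cannot imply a superpolynomial lower bound for multilinear branching programs,
even for programs that must be generated in deterministic polynomial time.

\section{Conclusions}

We have shown that greedy orders and shared seeds, applied over a hierarchy
of parts, give explicit balanced-chain systems of polynomial size. The exponent
is a very large constant that we have not tried to reduce, and its distance
from the quadratic lower bound remains open. It would also be interesting to
replace the auxiliary variables of Theorem~\ref{thm:abp} by explicit constants
of polynomial bit length.

The sharing of seeds in Lemma~\ref{lem:excess} relies only on the fact that
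different sets may use different seeds. It may therefore remove $\log\log n$
factors from other explicit covering families built by repeated hashing.

\end{document}
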